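# Localisation of random surfaces and long-range order for three colours in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniform homomorphism and Lipschitz height functions on $\mathbb Z^d$ are localised for every $d\ge3$. This was known only in sufficiently high dimensions. We construct translation-invariant Gibbs measures in $d\ge3$ for essentially every even nearest-neighbour potential, with real or integer heights and no convexity or monotonicity assumption. We also prove that the three-state Potts antiferromagnet has long-range order at low temperature for every $d\ge3$, as conjectured by Kotecký. The localisation proofs use the level-set contraction that Yang and Ma developed for ranking from pairwise comparisons, with the spectral gap of the comparison graph replaced by a new Poincaré inequality.

## 1. Introduction

### Previous results

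**Homomorphisms.** An integer-valued function on a graph is a *homomorphism* if it changes by exactly 1 along each edge, and *Lipschitz* if it changes by at most 1. Uniform homomorphisms delocalise on $\mathbb Z^2$ [CPST]. They are conjectured to localise for all $d\ge3$; see [CPST, §1] for the history. Peled [Pel] proved localisation for both models in sufficiently high dimensions. Galvin, Kahn, Randall and Sorkin [GKRS] independently obtained parallel results for proper 3-colourings.

**General potentials.** Brascamp, Lieb and Lebowitz [BLL] proved localisation in $d\ge3$ for uniformly convex potentials $U$, and conjectured it for very general even $U$. For real heights it is now also known in the following cases:

- $U(t)=|t|$ [BFL];
- convex $U$ with $U''>0$ almost everywhere [MP];
- some degenerate convex $U$ of polynomial growth [Dar];
- $U'(t)\ge\min(\varepsilon t,(1+\varepsilon)/t)$ for $t>0$, by Sellke [Sel].

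Buchholz, Cotar and Schweiger [BCS] give finer results for a subclass of Sellke's potentials. These results do not cover general non-monotone potentials, or the hammock potential, which is $0$ on $[-1,1]$ and $\infty$ elsewhere. For integer heights, Sheffield [She] conjectured localisation for all convex potentials and slopes. Adhikari, Gheissari and Peled [AGP] proved this when two coordinates have zero slope and even, low-temperature interactions.

**The Potts antiferromagnet.** Kotecký [Kot] conjectured that the three-state model orders at low temperature in high dimensions, possibly already for $d=3$. For sufficiently large $d$, this was proved in [Pel, GKRS] at zero temperature and by Feldheim and Spinka [FS] at positive temperature.

### New results

Throughout, $d\ge3$, and $\partial\Lambda$ is the outer vertex boundary of $\Lambda$.

**Theorem 1.** *Let $\Lambda\subset\mathbb Z^d$ be finite. Let $h$ be uniform among the functions on $\Lambda\cup\partial\Lambda$ that vanish on $\partial\Lambda$ and are*

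*(a) homomorphisms, where we assume that $\partial\Lambda$ consists of even sites; or*

*(b) Lipschitz.*

*Then $\mathbb P(|h_x|>t)\le Ce^{-ct}$ for all $x\in\Lambda$ and $t\ge0$, where $C,c>0$ depend only on $d$.*

In particular, the variance of $h_x$ is bounded and $\mathbb E\|h\|_\infty=O(\log(2|\Lambda|))$.

Next let $\mathbb H$ be $\mathbb Z$ or $\mathbb R$, with counting or Lebesgue measure, and consider the Hamiltonian $\sum_{x\sim y}U(h_x-h_y)$.

**Theorem 2.** *Let $U:\mathbb H\to\mathbb R\cup\{\infty\}$ be even, measurable and bounded below. Suppose that $\int e^{-U}<\infty$ and that $U$ is bounded above on some nonempty open subset of $\mathbb H$. Then there is a translation-invariant Gibbs measure on $\mathbb H^{\mathbb Z^d}$. For all $b>0$ and integers $j\ge0$ it satisfies*
$$\mathbb P(|h_0|>Cjb)\le4^{-j}+C\,\mathbb P(|h_{e_1}-h_0|\ge b),$$
*where $C$ depends only on $d$.*

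The Potts antiferromagnet has spins $c_x\in\mathbb Z/3\mathbb Z$ and Hamiltonian $\beta\sum_{x\sim y}\mathbf 1\{c_x=c_y\}$. The case $\beta=\infty$ means proper colourings. Write $(-1)^x$ for the parity sign of $x$, and let $\zeta=e^{2\pi i/3}$.

**Theorem 3.** *There is $\beta_0(d)<\infty$ with the following property. For every $\beta\in[\beta_0,\infty]$ there are $\delta>0$ and a Gibbs measure, invariant under even translations, such that*
$$\mathbb P(c_x=0)=\tfrac13+2(-1)^x\delta,\qquad \mathbb P(c_x=1)=\mathbb P(c_x=2)=\tfrac13-(-1)^x\delta .$$
*There are at least six Gibbs measures that are ergodic under even translations and have distinct nonzero staggered magnetisations $\mathbb E[\zeta^{c_0}-\zeta^{c_{e_1}}]$. For $\beta=\infty$ these measures have maximal entropy.*

Theorem 2 proves the Brascamp–Lieb–Lebowitz conjecture in its Gibbs-measure form. We prove tightness under zero boundary conditions only for the models of Theorem 1, and we do not claim that the tails there are sharp. In Theorem 3, $\beta_0$ is not explicit and we do not classify the phases.

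### Method

Yang and Ma [YM] bound the entrywise error of ranking estimators by an iteration of De Giorgi–Stampacchia type. They centre the error at a median and truncate it between levels $t$ and $t+a$. They then apply a Poincaré inequality for functions supported on at most half of the vertices. Each step of size $a$ shrinks the level set by a factor of four. Nothing is linearised, so the scheme suits hard constraints and irregular potentials.

The obstacle is that $\mathbb Z^d$ has no spectral gap. We show that a stationary field nevertheless satisfies
$$\mathbb E\operatorname{Var}\big(g(h_0)\mid\mathcal I\big)\le K(d)\,\mathbb E\big(g(h_{e_1})-g(h_0)\big)^2$$
for every bounded $g$, provided it is reflection positive in all coordinate and diagonal hyperplanes through sites. Here $\mathcal I$ is the translation-invariant σ-field. Unlike the infrared bound of [FSS], this does not use Gaussian domination. Coordinate and diagonal reflections were previously combined to study two-point functions in [ADC, Qiu].

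Section 2 proves the inequality, and Section 3 runs the contraction. No torus carries all the required reflections, so Section 5 constructs Gibbs measures that do. Theorems 1 and 2 follow from the contraction. Theorem 3 uses the spectral bound behind the inequality.

## 2. A Poincaré inequality from reflections

Spins $\sigma_x$ take values in a Polish space. A lattice isometry $g$ acts on functions by $gF(\sigma)=F((\sigma_{gx})_x)$, and $T_x$ denotes translation by $x$. A function has *range $R$* if it depends only on the spins in $\{|x|\le R\}$. It is *local* if it has finite range.

The *roots* are the vectors $\pm e_i$ and $\pm e_i\pm e_j$ with $i\ne j$. For a root $\alpha$ and $n\in\mathbb Z$, put
$$\check\alpha=2\alpha/|\alpha|^2,\qquad s_{\alpha,n}x=x-(\alpha\cdot x-n)\check\alpha,\qquad s_\alpha=s_{\alpha,0}.$$
Then $s_{\alpha,n}=T_{\check\alpha}^ns_\alpha$. Along an edge, $\alpha\cdot x$ changes by at most 1, so the mirror $\{\alpha\cdot x=n\}$ separates its two sides.

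**Definition.** A translation-invariant probability measure is *mirror positive* if it is invariant under every $s_{\alpha,n}$ and
$$\mathbb E[F\cdot s_{\alpha,n}F]\ge0 \tag{1}$$
for every bounded real local $F$ depending only on $\{\alpha\cdot x\le n\}$.

By approximation, (1) extends to all real $L^2$ functions of the half-space. A finite nearest-neighbour system that is symmetric about a separating mirror satisfies (1) for that mirror. Indeed, given the spins on the mirror, the two sides are independent and have reflected laws.

Fix a mirror-positive measure. In this section all functions are real and in $L^2$, and $C$ depends only on $d$ and the range $R$.

For finitely supported $a:\mathbb Z^d\to\mathbb C$, write $a*F=\sum_xa_xT_xF$. The spectral measure $S_F$ on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ is defined by
$$\|a*F\|^2=\int|\hat a|^2\,dS_F .$$
Let $dk$ be normalised Haar measure. For a measure $S$, let $M_\alpha S$ be the average of its translates by $t\alpha$, $t\in[0,2\pi]$. If $a^n$ is the restriction of $a$ to the layer $\{\alpha\cdot x=n\}$, then
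$$\int|\hat a|^2\,d(M_\alpha S_F)=\sum_n\|a^n*F\|^2. \tag{2}$$
Every nonnegative continuous function is a uniform limit of functions $|\hat a|^2$, so these functions suffice to test inequalities between measures. By splitting $a$ into real and imaginary parts, it is enough below to consider real $a$.

**Lemma 4.** *If $D$ has range $R$ and $s_\alpha D=-D$, then $S_D\le CM_\alpha S_D$.*

*Proof.* Write $T=T_{\check\alpha}$ and $r=\lceil2R\rceil+1$. Let $\mathcal K$ be the space of local functions $G$ that depend only on $\{|\alpha\cdot x|\le r\}$ and satisfy $s_\alpha G=-G$. For $j\ge r$, (1) shows that
$$B_j(G,G'):=\langle G,s_{\alpha,j}G'\rangle=-\langle G,T^jG'\rangle$$
is a positive semidefinite symmetric form on $\mathcal K$. Moreover,
$$0\le\frac1N\Big\|\sum_{j=0}^{N-1}T^jG\Big\|^2\le(2r-1)\|G\|^2-2\sum_{j=r}^{N-1}\Big(1-\frac jN\Big)B_j(G,G).$$
Letting $N\to\infty$ gives $\sum_{j\ge r}B_j(G,G)\le r\|G\|^2$.

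Now take finitely many $G_j\in\mathcal K$ and expand $\|\sum_jT^jG_j\|^2$. A term with $|i-j|<r$ is at most $\frac12(\|G_i\|^2+\|G_j\|^2)$. A term with $l=|i-j|\ge r$ is at most $\frac12(B_l(G_i,G_i)+B_l(G_j,G_j))$. Therefore
$$\Big\|\sum_jT^jG_j\Big\|^2\le4r\sum_j\|G_j\|^2 .$$

Each $a^{2j}*D$ has the form $T^jG_j$ with $G_j\in\mathcal K$. The odd layers have the same form after one common translation. Hence $\|a*D\|^2\le8r\sum_n\|a^n*D\|^2$, and (2) finishes the proof. ∎

This lemma is a relative of the Lyons–Zheng forward–backward martingale bound for reversible chains.

Put $q_\alpha(k)=|1-e^{i\check\alpha\cdot k}|^2$. Then $q_\alpha S_F$ is the spectral measure of the local function $(T_{\check\alpha}-1)F$.

**Lemma 5.** *If $F$ has range $R$, then $(\sin k_1)^{2d}S_F\le C\|F\|^2dk$.*

*Proof.* Fix a root $\alpha$ and put $F^\pm=(F\pm s_\alpha F)/2$. The function $F^-$ is odd under $s_\alpha$. The function $(T_{\check\alpha}-1)F^+$ is odd under $s_{\alpha,1}$, so a translate of it is odd under $s_\alpha$. Since $q_\alpha\le4$, Lemma 4 gives $q_\alpha S_{F^\pm}\le CM_\alpha S_{F^\pm}$.

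The parallelogram law gives $S_F+S_{s_\alpha F}=2S_{F^+}+2S_{F^-}$. Also $M_\alpha S_{s_\alpha F}=M_\alpha S_F$ by (2), because $s_\alpha$ commutes with translations parallel to its mirror. Thus, for every $F$ of range $R$,
$$q_\alpha S_F\le CM_\alpha S_F. \tag{3}$$

Let $\alpha_1,\dots,\alpha_d$ be linearly independent roots. The operators $M_\alpha$ preserve order, so repeated use of (3) gives
$$q_{\alpha_1}\cdots q_{\alpha_d}S_F\le CM_{\alpha_1}(q_{\alpha_2}\cdots q_{\alpha_d}S_F)\le\dots\le CM_{\alpha_1}\cdots M_{\alpha_d}S_F=C\|F\|^2dk .$$
Take $\alpha_1=e_1$ and $\alpha_j=e_1\pm e_j$ for $j\ge2$, and sum over the choices of sign. The claim follows because $q_{e_1}=4\sin^2k_1$ and $q_{e_1+e_j}+q_{e_1-e_j}\ge\frac12q_{e_1}$. ∎

**Proposition 6.** *If $D$ has range $R$ and $s_{e_i}D=-D$ for some $i$, then $S_D\le C\|D\|^2dk$.*

*Proof.* Take $i=1$ and write $M=M_{e_1}$. By Lemma 4, $S_D\le C_0MS_D$. Choose $\varepsilon>0$ so that the set $A=\{|\sin k_1|<\varepsilon\}$ has Haar measure at most $1/(2C_0)$. Since $MS_D$ is invariant in the $k_1$ direction,
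$$M(\mathbf 1_AS_D)\le C_0M(\mathbf 1_AMS_D)\le\tfrac12MS_D .$$
It follows from this and Lemma 5 that
$$MS_D\le2M(\mathbf 1_{A^c}S_D)\le C\varepsilon^{-2d}\|D\|^2dk.$$
Now use $S_D\le C_0MS_D$ once more. ∎

Call $F$ *symmetric* if $s_{e_i}F=F$ for all $i$. Put $\mathcal E(F)=\sum_i\|T_{e_i}F-F\|^2$.

**Corollary 7.** *If $F$ is symmetric and has range $R$, then*
$$S_F\le\frac{C\,\mathcal E(F)}{\sum_i\sin^2k_i}\,dk\quad\text{on }\mathbb T^d\setminus\{0,\pi\}^d, \tag{4}$$
*and*
$$\|F-\mathbb E[F\mid\mathcal I]\|^2\le C\,\mathcal E(F). \tag{5}$$

*Proof.* The function $T_{e_i}F-T_{-e_i}F$ is odd under $s_{e_i}$ and has spectral measure $4\sin^2k_i\,S_F$. Apply Proposition 6 and sum over $i$ to get (4).

The left side of (5) equals $S_F(\mathbb T^d\setminus\{0\})$. The density in (4) is integrable because $d\ge3$. The atoms in $\{0,\pi\}^d\setminus\{0\}$ have total mass at most $\mathcal E(F)/4$. ∎

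## 3. Level-set contraction

**Lemma 8.** *Under a mirror-positive measure, every $\mathcal I$-measurable function $Y$ is, up to null sets, measurable with respect to each half-space and to the tail σ-field. It is also fixed by every $s_{\alpha,n}$.*

*Proof.* We may assume that $Y$ is real and bounded. For local $F$ we have $\|Y-T_xF\|=\|Y-F\|$. Translating local approximations of $Y$ proves the measurability claims. For $s=s_{\alpha,n}$, the function $Z=Y-sY$ is translation invariant and odd under $s$. So (1) applies to it and gives $0\le\mathbb E[Z\,sZ]=-\mathbb EZ^2$. ∎

The next proposition is the counterpart of the contraction in [YM, Appendix B].

**Proposition 9.** *There is $K=K(d)\ge1$ with the following property. Let $h$ be a mirror-positive real field, and let $m$ be the smallest conditional median of $h_0$ given $\mathcal I$. For all $b>0$ and integers $j\ge0$,*
$$\mathbb P\big(|h_0-m|>4\sqrt K\,jb\big)\le4^{-j}+6K\,\mathbb P(|h_{e_1}-h_0|>b).$$

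*Proof.* By Lemma 8, the field $(h_x,m)_x$ is mirror positive. Its invariant σ-field is again $\mathcal I$. For $t\ge0$, put
$$a=4\sqrt Kb,\qquad F=\min\{(h_0-m-t)_+,a\},\qquad u(t)=\mathbb P(h_0-m>t).$$
The truncation $F$ is a one-site function of this field. By (5) and symmetry under coordinate permutations, for a suitable $K(d)$,
$$\|F-\mathbb E[F\mid\mathcal I]\|^2\le K\|T_{e_1}F-F\|^2.$$
Since $\mathbb P(F\ne0\mid\mathcal I)\le\frac12$, Cauchy–Schwarz gives $\mathbb E[F\mid\mathcal I]^2\le\frac12\mathbb E[F^2\mid\mathcal I]$. Hence
$$a^2u(t+a)\le\|F\|^2\le2K\|T_{e_1}F-F\|^2 .$$

The difference $T_{e_1}F-F$ vanishes unless $h_0$ or $h_{e_1}$ exceeds $m+t$. Its modulus is at most $\min\{|h_{e_1}-h_0|,a\}$. With $\varepsilon=\mathbb P(|h_{e_1}-h_0|>b)$, its squared norm is therefore at most $2b^2u(t)+a^2\varepsilon$. Thus
$$u(t+a)\le\tfrac14u(t)+2K\varepsilon .$$
Since $u(0)\le\frac12$, iteration gives $u(ja)\le\frac124^{-j}+\frac83K\varepsilon$. The lower tail is treated in the same way. ∎

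## 4. Proof of Theorem 1

We use a theorem of Benjamini, Häggström and Mossel [BHM, Proposition 2.3]: *if $h$ is a uniform homomorphism on a finite connected bipartite graph, pinned to zero at one vertex, then $|h|$ is positively associated.*

**(a)** Call a finite set *admissible* if its outer boundary is even. Fix an admissible $\Lambda$ and an even $N\ge2$. Identify $\partial\Lambda$ to a single root, and join each even site of $\Lambda$ to the root by a new path of length $N$. Let $\mathbb P_{\Lambda,N}$ be the uniform law on homomorphisms of this graph that vanish at the root.

Its marginal on $\Lambda$ has weights $\prod_{x\text{ even}}\binom N{(N+h_x)/2}$. So $|h|\le N+1$ on $\Lambda$, and the marginal converges to the law in the theorem as $N\to\infty$. It suffices to prove a bound uniform in $\Lambda$ and $N$.

*A mirror-positive limit.* Let $\Lambda\subset\Lambda'$ be admissible. Conditioning $\mathbb P_{\Lambda',N}$ on $\{h=0\text{ on }\partial\Lambda\}$ gives $\mathbb P_{\Lambda,N}$ inside $\Lambda$. This event is decreasing in $|h|$, so the law of $|h|$ increases stochastically with the domain.

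This law therefore converges to a limit $\mu_N$ that does not depend on the exhausting sequence. In particular, $\mu_N$ is invariant under all parity-preserving isometries, which include every $s_{\alpha,n}$. Exhausting by the sets $\Lambda\cup s_{\alpha,n}\Lambda$ gives (1). So the average $\tilde\mu_N$ of $\mu_N$ and its shift by $e_1$ is mirror positive.

*Ergodicity.* Let $A,B\ge0$ be decreasing functions of $|h|$ restricted to an admissible set $\Lambda$. For large even $x$, positive association gives
$$\mu_N(A)\mu_N(B)\le\mu_N(A\,T_xB)\le\mathbb E_{\Lambda,N}[A]\,\mathbb E_{\Lambda,N}[B].$$
For the upper bound, condition in a larger finite domain on $h=0$ on $\partial\Lambda\cup(\partial\Lambda+x)$. Letting $\Lambda\uparrow\mathbb Z^d$ shows that $\mu_N$ is mixing under even translations. Hence $\tilde\mu_N$ is ergodic.

*Contraction.* Apply Proposition 9 to $\tilde\mu_N$ with $b=1$, and put $a=4\sqrt K$. We obtain a deterministic number $m_N$ such that
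$$\mu_N\big(\big||h_0|-m_N\big|>ja\big)\le2\cdot4^{-j}. \tag{6}$$

*Bounding the median.* Let $k\ge0$ be even, and suppose that $h_0=k+2$. Reflect $h$ about level $k+1$ on the component of $\{h>k+1\}$ that contains the origin. The result is a homomorphism that vanishes at the root and equals $k$ at the origin. This map is injective, because the reflected set is the component of the origin in $\{h\ne k+1\}$ both before and after.

Hence $\mathbb P_{\Lambda,N}(h_0=k)$ is nonincreasing in even $k\ge0$. By sign symmetry, $\mu_N(|h_0|=k)\le2/(k+1)$. On the other hand, (6) with $j=1$ gives an even $k\ge m_N-a$ with $\mu_N(|h_0|=k)\ge1/(2a+2)$. Therefore $m_N\le5a+3$.

By (6) and stochastic domination, for all even $x\in\Lambda$,
$$\mathbb P_{\Lambda,N}(|h_x|>5a+3+ja)\le2\cdot4^{-j}.$$
Every odd site has an even neighbour, so (a) follows.

**(b)** We use Yadin's bijection; see [Pel]. Let $f$ be a homomorphism on $\mathbb Z^d\times K_2$ that is even at even vertices, and let $g_x$ be the larger of its two values above $x$. The map $f\mapsto g$ is a bijection onto Lipschitz functions. Its inverse places $g_x-1$ and $g_x$ above $x$ according to parity.

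Let $x^*$ be the even vertex above $x$. Pin $f(x^*)=0$ for $x\notin\Lambda$, and run the proof of (a) for the field $|f(x^*)|$. The role of $\partial\Lambda$ is played by the vertices $x^*$ with $x$ at distance 1 or 2 from $\Lambda$. Every finite $\Lambda$ is now admissible, and we take $b=2$. Lattice isometries lift to parity-preserving automorphisms, and reflections lift trivially on $K_2$, so each step applies.

This gives exponential tails for $g$, which is a uniform Lipschitz function with boundary values in $\{0,1\}$. By the standard monotonicity in boundary values (Holley's inequality), $g$ stochastically dominates the function with zero boundary values. That function is symmetric in law, so (b) follows. ∎

## 5. Mirror-positive Gibbs measures always exist

**Theorem 10.** *Let $\Sigma$ be a Polish space with a probability measure $\lambda$. Let $V:\Sigma^2\to\mathbb R$ be bounded, measurable and symmetric. The model with a priori measure $\lambda$ and Hamiltonian $\sum_{x\sim y}V(\sigma_x,\sigma_y)$ has a mirror-positive Gibbs measure.*

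It is classical that generic interactions have a unique equilibrium state. We obtain such uniqueness using only perturbations that preserve reflection positivity. Tori adapted to different mirrors then have the same limit.

We use the following standard facts [Geo, Chapters 15–16]. Let $f$ be a uniform limit of bounded local functions. Its pressure is
$$p(f)=\max_\nu\{\operatorname{Ent}(\nu)+\nu(f)\},$$
where $\nu$ ranges over translation-invariant laws and $\operatorname{Ent}$ is specific entropy relative to $\lambda$. The maximisers are the *equilibrium states* of $f$.

- The pressure is convex and 1-Lipschitz. It is the limiting log-partition function per site.
- The sets $\{\operatorname{Ent}\ge-C\}$ are compact for convergence on bounded local functions. So if $f_n\to f$ uniformly, equilibrium states of $f_n$ have a cluster point, which is an equilibrium state of $f$.
- The right derivative of $t\mapsto p(f+tF)$ at $0$ is the maximum of $\nu(F)$ over equilibrium states of $f$.
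- The equilibrium states of $f_0=-\sum_iV(\sigma_0,\sigma_{e_i})$ are exactly the translation-invariant Gibbs measures.

Let $\mathcal W$ be the group of signed coordinate permutations. It is generated by the reflections $s_\alpha$. Write $\bar\nu$ for the average of $\nu$ over $\mathcal W$.

### Step 1. Auxiliary spins

A *gadget* is a finite probability space $\Xi$ with a symmetric measurable function $\kappa:(\Sigma\times\Xi)^2\to[-1,1]$. On a finite graph $G$ of maximum degree at most $2d$, let the $\eta_x$ be independent samples from $\Xi$, and set
$$Z_G^\kappa(z;\sigma)=\mathbb E_\eta\prod_{xy\in E(G)}\big(1+z\,\kappa((\sigma_x,\eta_x),(\sigma_y,\eta_y))\big).$$

Expanding the product gives a gas of vertex-disjoint connected edge sets $\gamma$, with activities of modulus at most $|z|^{|\gamma|}$. By the Kotecký–Preiss theorem [KP], there is $z_*=z_*(d)\in(0,1)$ such that the cluster expansion of $\log Z_G^\kappa$ converges absolutely for $|z|\le z_*$. Moreover, the clusters containing any given site have total absolute weight at most 1.

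Share the weight of each cluster equally among its sites. Then
$$\log Z_G^\kappa(z;\sigma)=\sum_{x\in G}\sum_{n\ge1}z^nf^\kappa_{n,x}(\sigma),\qquad |f^\kappa_{n,x}|\le z_*^{-n}, \tag{7}$$
where $f^\kappa_{n,x}$ is determined by the ball of radius $n$ around $x$ and its spins. Let $f_n^\kappa$ be this function at the origin of $\mathbb Z^d$, and put $f^\kappa(z)=\sum_nz^nf_n^\kappa$.

### Step 2. Gadgets detect all patterns

*Claim. There is a countable family of gadgets such that, for translation-invariant $\nu$, the numbers $\nu(f_n^\kappa)$ determine $\bar\nu$.*

Let $B=\{0,\dots,l\}^d$ with $l\ge1$, and let $n=|E(B)|$. For each $u\in B$, choose the indicator $\chi_u$ of a set in a fixed countable algebra generating the Borel sets of $\Sigma$.

An auxiliary spin consists of a uniform label $u\in B$ and one sign $\eta^e$ for each edge $e$ of $B$ at $u$. The signs are uniform subject to having product 1. For $e=uv$, define $\kappa_e$ on a pair of sites $x,y$ as follows. If their labels are $u,v$ respectively, it equals
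$$\chi_u(\sigma_x)\chi_v(\sigma_y)\,\eta_x^e\eta_y^e.$$
It is defined symmetrically when the labels are $v,u$, and is zero otherwise. Our family consists of all the gadgets $\kappa=\sum_e\epsilon_e\kappa_e$ with $\epsilon\in\{\pm1\}^{E(B)}$.

Regard $Z_G^\kappa$ as a polynomial in the $\epsilon_e$. A squarefree monomial $\prod_{e\in E'}\epsilon_e$ arises by placing each $e\in E'$ on a different edge of $G$. At a site with label $u$, the signs average to zero unless the placed edges meeting that site are either none or all of the edges of $B$ at $u$.

Since $B$ is connected, a nonzero term has $E'=\emptyset$ or $E'=E(B)$. In the second case the placement is a graph homomorphism $\iota:B\to G$. It is injective because each site has only one label. So, modulo the squares $\epsilon_e^2$,
$$\log Z_G^\kappa\equiv Z_G^\kappa-1\equiv z^n\Big(\prod_e\epsilon_e\Big)|B|^{-|B|}\sum_{\iota\text{ injective}}\ \prod_{u\in B}\chi_u(\sigma_{\iota u}). \tag{8}$$

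Every injective homomorphism $B\to\mathbb Z^d$ is the restriction of an isometry. To see this, note that it maps unit squares to unit squares. So all edges crossing one coordinate cut of $B$ have the same increment, and cuts in different directions have orthogonal increments. Parallel cuts then have increments that agree up to sign, and injectivity forbids a change of sign.

Finally, $f_n^\kappa$ is homogeneous of degree $n$ in $\epsilon$. Averaging $(\prod_e\epsilon_e)f_n^\kappa$ over all sign vectors therefore extracts the coefficient of $\prod_e\epsilon_e$. Take $\nu$-expectations in (7) and (8) on large cubes $G$, and divide by $|G|$. The numbers $\nu(f_n^\kappa)$ then determine $\bar\nu(\prod_u\chi_u(\sigma_u))$, which proves the claim.

### Step 3. A generic perturbation

List the gadgets as $\kappa_1,\kappa_2,\dots$, repeating each one infinitely often. Fix $J\ge1$. For $j\ge J$, choose $z_j$ independently and uniformly in $(0,2^{-j}z_*)$, and put
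$$f=f_0+\sum_{j\ge J}f^{\kappa_j}(z_j),\qquad\text{so that}\quad\|f-f_0\|_\infty\le2^{2-J}.$$
The pressure is Lipschitz in each $z_j$. By Fubini's theorem, almost surely all the partial derivatives $\partial p/\partial z_j$ exist. Fix such a choice of the $z_j$.

By the variational formula, every equilibrium state $\nu$ of $f$ satisfies
$$\nu\big((f^{\kappa_j})'(z_j)\big)=\partial p/\partial z_j.$$
Take two equilibrium states $\nu,\nu'$ and a gadget $\kappa$ from the family. The analytic function $z\mapsto(\nu-\nu')((f^\kappa)'(z))$ has zeros accumulating at 0, so it vanishes identically. By Step 2, *all equilibrium states of $f$ have the same average $\bar\nu$.*

### Step 4. Tori

Fix a root $\alpha$. Let $G_L$ be the quotient of $\mathbb Z^d$ by $L(\alpha^\perp\cap\mathbb Z^d)+L\mathbb Z\check\alpha$. On $G_L$, the layer index $\alpha\cdot x$ is defined modulo $2L$. The reflection $s_{\alpha,n}$ fixes layers $n$ and $n+L$ pointwise, and exchanges the two halves between them.

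Let $\mathbb P_L$ have density proportional to
$$e^{-\sum_{x\sim y}V(\sigma_x,\sigma_y)}\prod_{j\ge J}Z_{G_L}^{\kappa_j}(z_j;\sigma)$$
with respect to $\lambda^{G_L}$. This is the marginal of a nearest-neighbour model with positive symmetric edge weights $e^{-V}\prod_j(1+z_j\kappa_j)$. Hence it is reflection positive for every $s_{\alpha,n}$. By (7), for bounded local $F$,
$$\frac1{|G_L|}\log\mathbb E_L\exp\Big(\sum_xT_xF\Big)\longrightarrow p(f+F)-p(f). \tag{9}$$

### Step 5. Every equilibrium state is reflection invariant

Let $D$ be bounded and local with $s_\alpha D=-D$. Choose an integer $r\ge1$ so that $D$ depends only on $\{|\alpha\cdot x|\le r\}$. In this step, constants may depend on $D$.

Take $m>2r$ and let $L$ be a multiple of $m$. Cut $G_L$ into $2L/m$ slabs along the layers whose index is divisible by $m$. Put
$$X_j=\sum_{jm+r\le\alpha\cdot x\le(j+1)m-r}T_xD .$$
Reflection in the wall between slabs $j$ and $j+1$ sends $X_j$ to $-X_{j+1}$.

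The chessboard estimate [FILS, Theorem 4.1] applies to a product of nonnegative functions, one for each slab. It bounds the expectation of the product by the geometric mean of the expectations obtained by reflecting a single factor into all the slabs. With translation invariance, it gives, for $t>0$,
$$\mathbb E_Le^{t\sum_jX_j}\le\mathbb E_Le^{t\sum_j(-1)^jX_j}. \tag{10}$$

Let $A$ be the average of $T_xD$ over $x\in[-l,l]^d$, where $l\ge1$. Choose $y$ with $\alpha\cdot y=m$, and put $Q=\frac12|A-T_yA|$. The sign $\tau(x)=(-1)^{\lfloor\alpha\cdot x/m\rfloor}$ satisfies $\tau(x+y)=-\tau(x)$. Therefore
$$\sum_j(-1)^jX_j=\sum_x\tau(x)T_xA+O(l|G_L|/m)\le\sum_xT_xQ+O(l|G_L|/m).$$
Also $\sum_jX_j=\sum_xT_xD+O(|G_L|/m)$. So (9) and (10) give
$$p(f+tD)\le p(f+tQ)+Ctl/m.$$

Take right derivatives at $t=0$. By Step 3, every equilibrium state is bounded above by the measure $|\mathcal W|\bar\nu$. Thus every equilibrium state $\nu$ satisfies
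$$\nu(D)\le|\mathcal W|\,\bar\nu(Q)+\frac{Cl}m\le|\mathcal W|\,\big\|A-\mathbb E_{\bar\nu}[D\mid\mathcal I]\big\|_{L^1(\bar\nu)}+\frac{Cl}m .$$
Let $m\to\infty$ and then $l\to\infty$. The ergodic theorem gives $\nu(D)\le0$. Applying this to $D=\pm(F-s_\alpha F)$ shows that $\nu$ is invariant under $s_\alpha$.

### Step 6. Conclusion

The root $\alpha$ was arbitrary, so every equilibrium state of $f$ equals $\bar\nu$. Hence $t\mapsto p(f+tF)$ is differentiable at 0. By (9) and convexity, $\mathbb E_LF\to\bar\nu(F)$ for every bounded local $F$. This holds for the tori of every root, so $\bar\nu$ is mirror positive.

Now let $J\to\infty$ and take a cluster point. It is mirror positive and is an equilibrium state of $f_0$, hence a Gibbs measure. ∎

## 6. Proof of Theorem 2

Normalise $U$ so that $w=e^{-U}\le1$. For $N\ge1$, consider the model with edge weight $w_N=\max(w,e^{-N})$ and a priori measure $e^{-|h|/N}dh$. This a priori measure has mass at most $3N$. Theorem 10 gives a mirror-positive Gibbs measure $\mu_N$. Let $\nu_N$ be the law of $\phi=h-m$, where $m$ is the median from Proposition 9.

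### An entropy bound

Let $p_N$ be the pressure of this model, computed with the unnormalised a priori measure. Choose $a\in\mathbb H$ and a bounded set $I$ of positive measure such that $w$ is bounded away from zero on $a+I-I$. Restricting even heights to $I$ and odd heights to $a+I$ shows that $\inf_Np_N>-\infty$.

Let $B$ be a cube with lowest corner $v$. Let $\rho_B$ be the measure with density $\prod_{xy\in E(B)}w(h_x-h_y)$ on configurations in $B$ with $h_v=0$. It is finite, as one sees by keeping only a spanning tree. Let $\psi\ge0$ be a bounded measurable function of the height differences in $B$. We claim that
$$\limsup_N\mu_N(\psi)\le C_{B,U}+\log\int e^\psi\,d\rho_B. \tag{11}$$

Tile a large cube $\Delta$ by translates of $B$. In the partition function of $\Delta$, insert a factor $e^\psi$ for each tile. Since $\mu_N$ is an equilibrium state, the Gibbs variational inequality bounds the logarithm of the result below by
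$$|\Delta|\big(p_N+\mu_N(\psi)/|B|\big)-o(|\Delta|).$$

For an upper bound, keep only the edges inside tiles, together with one edge from the lowest corner of each tile to the preceding tile in direction $e_1$. Integrate out each row of tiles from last to first. Every tile except the first in its row contributes a factor of at most
$$\|w\|_1\int e^\psi d\rho_B+e^{\|\psi\|_\infty}\big(|E(B)|+1\big)e^{-N}(3N)^{|B|}.$$
The first tiles contribute $e^{o(|\Delta|)}$ in total. Letting $\Delta\uparrow\mathbb Z^d$ and then $N\to\infty$ proves (11).

Taking $\psi=t\mathbf 1_A$ in (11), for an event $A$ determined by the height differences in $B$, gives
$$\rho_B(A)\le e^{-t}\quad\Longrightarrow\quad\limsup_N\mu_N(A)\le C'_{B,U}/t. \tag{12}$$

### Tightness

By (12), the laws of $h_{e_1}-h_0$ under $\mu_N$ are tight. By Proposition 9, so are the laws of $\phi_0$. Let $\nu$ be a weak subsequential limit of $\nu_N$. It is translation invariant. The tail bound in Theorem 2 follows from Proposition 9 and the portmanteau theorem.

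### The Gibbs property

Fix a finite $\Lambda$. Let $w_\Lambda(\xi\mid\phi)$ be the product of the weights $w$ over the edges meeting $\Lambda$, with heights $\xi$ inside $\Lambda$ and $\phi$ outside. Put $Z_\Lambda(\phi)=\int w_\Lambda(\xi\mid\phi)\,d\xi$.

The map $\phi\mapsto w_\Lambda(\cdot\mid\phi)$ is bounded and continuous into $L^1(d\xi)$. Indeed, keeping a spanning forest rooted at $\partial\Lambda$ gives $Z_\Lambda\le\|w\|_1^{|\Lambda|}$. Choose the forest to contain a given boundary edge. Then shifting the argument of that edge's factor by $t$ changes $w_\Lambda$ in $L^1$ by at most $\|w(\cdot-t)-w\|_1\|w\|_1^{|\Lambda|-1}$, which tends to zero with $t$.

Take a cube $B\supset\Lambda\cup\partial\Lambda$. Integrating first over $\Lambda$ shows that $\rho_B(Z_\Lambda=0)=0$. Apply (12) and the portmanteau theorem to the open sets $\{Z_\Lambda<\varepsilon\}$, and let $\varepsilon\downarrow0$. This gives $Z_\Lambda>0$, $\nu$-almost surely.

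By Lemma 8, $m$ is tail measurable. So the Gibbs property of $\mu_N$ implies that the measure
$$\mu_N(dh)\;(w_N)_\Lambda(\xi\mid\phi)\prod_{x\in\Lambda}e^{-(|\xi_x+m|-|m|)/N}\,d\xi$$
is invariant under exchanging $\xi$ and $\phi_\Lambda$. The last product tends to 1 uniformly in $m$ and in $\xi$ on compact sets. Also $w_N\to w$ uniformly.

Test this identity against bounded continuous local functions that are compactly supported in $(\xi,\phi_\Lambda)$. The $L^1$ continuity above lets us pass to the limit. Hence the finite measure $\nu(d\phi)\,w_\Lambda(\xi\mid\phi)\,d\xi$ is invariant under the same exchange. Integrating $F(\phi)/Z_\Lambda(\phi)$ against it, for $F\ge0$, gives
$$\nu(F)=\int\nu(d\phi)\,\frac1{Z_\Lambda(\phi)}\int F(\xi,\phi_{\Lambda^c})\,w_\Lambda(\xi\mid\phi)\,d\xi .$$
This is the Gibbs property. ∎

## 7. Proof of Theorem 3

For each $\beta<\infty$, take a mirror-positive Gibbs measure from Theorem 10. Average it over colour permutations to get $\mu_\beta$, which is still mirror positive.

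Let $\mu_\infty$ be any limit point as $\beta\to\infty$. It is mirror positive and colour symmetric. The variational principle gives $\mu_\beta(c_0=c_{e_1})=O(1/\beta)$. It also shows that $\operatorname{Ent}(\mu_\beta)$ is at least the maximal entropy of proper colourings. So $\mu_\infty$ is a Gibbs measure on proper colourings, and it has maximal entropy by upper semicontinuity.

Call a complex function $F$ *charged* if $F(c+1)=\zeta F(c)$, where $c+1$ means adding 1 to every colour. Call a measure *ordered* if $\mathbb E[F\mid\mathcal I]\ne0$ for some charged symmetric local $F$.

### Step 1. Every limit point $\mu_\infty$ is ordered

A proper colouring lifts to a homomorphism $h$, unique up to an additive constant, with $h_y-h_x\equiv c_y-c_x\pmod3$. The lift exists because four signs whose sum is divisible by 3 must sum to zero.

Put $H_x=h_x-h_0$, a local function of $c$. It satisfies $H_{x+y}=H_x+T_xH_y$. The function $D_i=h_{e_i}-h_{-e_i}$ is odd under $s_{e_i}$, so Proposition 6 gives $S_{D_i}\le C\,dk$.

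For $x\in(2\mathbb Z)^d$, the function $H_x$ is a finite sum of translates of the $\pm D_i$. So $S_{H_x}$ is absolutely continuous. The identity $(T_{2e_i}-1)H_x=(T_x-1)H_{2e_i}$ gives $\sin^2k_i\,S_{H_x}\le S_{D_i}$. Hence
$$\|H_x\|^2\le C\int\frac{dk}{\sum_i\sin^2k_i}<\infty,$$
uniformly in $x\in(2\mathbb Z)^d$. It follows that $\sup_{x\in\mathbb Z^d}\|H_x\|<\infty$.

Consider the Hilbert space of real $L^2$ functions invariant under $c\mapsto c+1$. The maps $v\mapsto T_xv+H_x$ form an affine isometric action of $\mathbb Z^d$ on it, and the orbit of 0 is bounded. The circumcentre $v$ of that orbit is a fixed point, so $T_xv=v-H_x$ for all $x$. Therefore
$$Y=\exp\big(2\pi i(c_0+v)/3\big)$$
is translation invariant, charged and of modulus 1. By Lemma 8 it is also symmetric.

Choose a local $F$ with $\|F-Y\|<1$, and project it orthogonally onto the charged symmetric functions. This projection preserves locality and fixes $Y$. For the projected function, $\|\mathbb E[F\mid\mathcal I]-Y\|<1$, so $\mathbb E[F\mid\mathcal I]\ne0$.

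### Step 2. The measure $\mu_\beta$ is ordered for all large $\beta$

Suppose not. Then some $\mu_\infty$ is a limit of unordered measures $\mu_{\beta_n}$ with $\beta_n\to\infty$. Let $F$ be charged, symmetric and local, and let $a_l$ be the uniform probability on $[-l,l]^d$.

Under $\mu_{\beta_n}$, the spectral measures of $\operatorname{Re}F$ and $\operatorname{Im}F$ have no atom at 0. At the other points of $\{0,\pi\}^d$ we have $|\hat a_l|\le1/l$. So (4) gives
$$\mathbb E_{\mu_{\beta_n}}|a_l*F|^2\le C_F\Big(\int\frac{|\hat a_l|^2\,dk}{\sum_i\sin^2k_i}+\frac1{l^2}\Big),$$
with $C_F$ independent of $n$. The same bound therefore holds under $\mu_\infty$. Its right side tends to 0 as $l\to\infty$, by dominated convergence. Thus $\mathbb E_{\mu_\infty}[F\mid\mathcal I]=0$ for every such $F$, which contradicts Step 1.

### Step 3. Order forces percolation

Fix $\beta\le\infty$ for which $\mu_\beta$ is ordered. We use the cluster representation of [WSK]. Given $c$, open each edge with endpoint colours $\{0,1\}$ independently with probability $1-e^{-\beta}$, and close all other edges. Call the joint law $\pi$. Its edge weights are:

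- $1-e^{-\beta}$ for an open edge, whose endpoints must have colours 0 and 1;
- $1$ for a closed edge with exactly one endpoint of colour 2;
- $e^{-\beta}$ for every other closed edge.

A *cluster* is a component, under open edges, of the sites coloured 0 or 1. Exchanging these two colours on a cluster changes no weight.

Let $\theta$ be the probability that the origin lies in an infinite cluster, and suppose that $\theta=0$. Given a local $F$, exchange 0 and 1 on all clusters that meet its support. This is a weight-preserving involution that changes finitely many spins. So it preserves $\pi$ and fixes every tail-measurable function.

It follows that $\mathbb E[F\mid\mathcal I]$ is unchanged when $F$ is composed with the transposition $(0\,1)$. By colour symmetry the same holds for every transposition, and hence for $c\mapsto c+1$. For charged $F$ this forces $\mathbb E[F\mid\mathcal I]=0$, a contradiction. Therefore $\theta>0$.

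### Step 4. Aligning the infinite clusters

This step follows Sheffield's idea of swapping infinite clusters [She]. On each cluster the colours alternate with parity. Recolour every infinite cluster so that its even sites have colour 0 and its odd sites have colour 1. Call the resulting joint law $\pi^+$ and its colour marginal $\nu^+$. Both are invariant under even translations.

The edge weights are unchanged by this recolouring. Also, the original configuration in a box is determined by the new one together with the original colours on the inner boundary of the box. This is because every recoloured site is joined to that boundary by an open path inside the box. Hence $\pi^+$ has at least the specific entropy of $\pi$.

Let $\mathcal F$ denote Shannon entropy plus expected log-weight, per site. Summing the joint weights over the edge variables gives the Potts weights. By Gibbs' inequality, $\mathcal F$ of a joint law is therefore at most $\mathcal F$ of its colour marginal, with equality for $\pi$. So
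$$\mathcal F(\nu^+)\ge\mathcal F(\pi^+)\ge\mathcal F(\pi)=\mathcal F(\mu_\beta).$$
Thus $\nu^+$ is a periodic equilibrium state. By the Lanford–Ruelle theorem, equilibrium states are Gibbs measures. That theorem also holds for subshifts of finite type [Rue], which covers $\beta=\infty$.

Since $\mu_\beta$ is translation invariant and colour symmetric, the colour probabilities at $x$ under $\nu^+$ are
$$\Big(\tfrac13+(-1)^x\tfrac\theta2,\ \ \tfrac13-(-1)^x\tfrac\theta2,\ \ \tfrac13\Big).$$
Averaging $\nu^+$ with its image under $(1\,2)$ gives the measure in the theorem, with $\delta=\theta/4$.

This measure has staggered magnetisation $6\delta$. So one of its ergodic components under even translations is an equilibrium state with staggered magnetisation $M\ne0$. Adding 1 to all colours multiplies $M$ by $\zeta$, and a unit translation multiplies it by $-1$. This gives six distinct ergodic Gibbs measures. ∎
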